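\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\divergenz}{div}
\DeclareMathOperator{\sign}{sign}
\def\R{{\mathbb{R}}}
\def\Oc{{\mathbb{O}}}
\def\A{{\mathcal{A}}}
\def\B{{\mathcal{B}}}
\def\Lo{{\mathcal{L}}}
\def\M{{\mathcal{M}}}
\def\Hm{{\mathcal{H}}}
\def\ol#1{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Entire minimal graphs of arbitrarily high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For every $d$ we construct, in a dimension depending on $d$, an
  entire minimal graph that grows faster than $|x|^d$. Each graph
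  resolves a singular algebraic cone by means of one additional
  dimension and thereby shows that the cone minimizes area. These
  hypercones have arbitrarily large density, split off no line and
  have singular sets that are not submanifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Results}
We consider entire solutions $u\colon\R^N\to\R$ of the minimal surface
equation
\begin{equation}\label{mse}\tag{MSE}
  \M[u]:=\left(1+|Du|^2\right)\Delta u-D^2u(Du,Du)=0.
\end{equation}
They are affine if $N\le7$. E. Bombieri and E. Giusti \cite{BG}
conjectured that they grow at most polynomially in every dimension.
The growth of a solution is tied to the area-minimizing hypercone that
appears in its blow-down. All singular area-minimizing hypercones
known to us are cones over isoparametric hypersurfaces, or products of
such cones with a Euclidean space, and the associated growth exponents
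are at most $7$. As far as we know, the following two questions have
remained open.
\begin{enumerate}[(A)]
\item Is the order of growth of entire minimal graphs bounded by a
  constant that does not depend on the dimension?
\item Is every area-minimizing hypercone the product of a Euclidean
  space and a cone with at most an isolated singularity?
\end{enumerate}
The answer to both is no. Set
\begin{equation}\label{dim eq}
  n_0=1,\quad n_1=8,\quad n_2=32,\quad
  n_i=2^{n_{i-1}}\quad\text{for }i\ge3.
\end{equation}

\begin{theorem}[Entire graphs]\label{graph thm intro}
  Let $k\ge1$ and $N=n_k$. There exist a homogeneous polynomial $f_k$
  of degree $2^k$ on $\R^N$, an exponent $\kappa_k$ with
  $\frac32\cdot2^k\le\kappa_k<\frac85\cdot2^k$, a constant $c$ and a
  smooth solution $u\colon\R^N\to\R$ of \eqref{mse} such that
  $\sign u=\sign f_k$ and
  \[R^{\kappa_k}\le\sup_{B_R}|u|\le c\left(1+R^{\kappa_k}\right)
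  \quad\text{for all }R>0.\]
\end{theorem}

The rescaled functions $u(\lambda x)/\lambda$ tend to $+\infty$ on
$\{f_k>0\}$ and to $-\infty$ on $\{f_k<0\}$ as $\lambda\to\infty$. We
call the common boundary of these sets the shadow of the graph.

\begin{theorem}[Area-minimizing cones]\label{cone thm intro}
  Let $N$, $f_k$ and $u$ be as in Theorem \ref{graph thm intro}, and
  set $C_k:=\{f_k=0\}\subset\R^N$.
  \begin{enumerate}[(i)]
  \item The cone $C_k$ is an area-minimizing boundary, and
    $C_k\times\R$ is the unique tangent cone of $\graph u$ at
    infinity.
  \item The density of $C_k$ at the origin is at least $(12/7)^{k/2}$.
  \item The cone $C_k$ is not invariant under any nontrivial
    translation.
  \item Up to rotations, the tangent cones of $C_k$ at its singular
    points are precisely the cones $C_i\times\R^{N-n_i}$,
    $1\le i\le k$.
  \item For $k\ge2$, the singular set of $C_k$ has dimension $N-8$ and
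    is not a $C^1$-submanifold in any neighborhood of the origin.
  \end{enumerate}
\end{theorem}

For $k=1$ we recover the Simons cone and the graph of E. Bombieri,
E. De Giorgi and E. Giusti \cite{BDG}. Adding variables on which $u$
does not depend gives examples in all dimensions above $n_k$. Theorem
\ref{graph thm intro} shows that the degree in the conjecture of
Bombieri and Giusti has to tend to infinity with the dimension. It
does not decide that conjecture in a fixed dimension.

\subsection*{An example}
Let $k=2$ and identify $\R^{32}$ with $\Oc^4$, where $\Oc$ denotes the
octonions. For $x=(v_1,w_1,v_2,w_2)$ write
\[y=2(v_1w_1+v_2w_2)=(y',y'')\in\R^4\times\R^4.\]
Then $f_2=|y'|^2-|y''|^2$. The quartic cone $C_2$ is singular along
the $24$-dimensional cone $\{y=0\}$. Near each point of that set other
than the origin, it looks like the product of the Simons cone and
$\R^{24}$. Where $|u|$ is large, the solution $u$ is comparable to
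\[f_2\cdot|y|\cdot|x|^p,\qquad p=\tfrac12\big(19-\sqrt{337}\big),\]
so $\kappa_2=6+p\approx6.32$. The next exponent $\kappa_3$ exceeds $12$.

\subsection*{Strategy of proof}
Our point of view resembles the one that M. S\'aez and O. Schn\"urer \cite{SS} used for
mean curvature flow. They replace a singular hypersurface by a smooth
complete graph with one more dimension, use powers of the height to
control that graph, and recover a weak solution as the boundary of the
set where the graph has escaped to infinity. We construct smooth graphs
for cones whose singular sets have many strata. All estimates are made
for the graph, and none of them distinguishes between the strata. The
whole region near the cone is handled at once by adding two powers of
the height to a barrier. That the cone minimizes area is read off from
the graph at the end.

The cones come from adding further dimensions: $C_k$ is the preimage
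of $C_{k-1}$ under a quadratic map $Y\colon\R^{n_k}\to\R^{n_{k-1}}$.
Formally, for hypersurfaces described by $Y(x)$ and $|x|$ alone, the
minimal surface equation turns into mean curvature flow in
$\R^{n_{k-1}}$ with time $-|x|^4/n_k$ when $n_k$ is large. From this
point of view we resolve the static singular flow $C_{k-1}$. This is
motivation only and is not used in the proofs. What makes the proofs
short is that the relevant Jacobi field on $C_k$ is an explicit
monomial. It yields a lower and an upper barrier of the same growth.

\subsection*{Literature}
The first non-affine entire minimal graph is due to E. Bombieri, E. De
Giorgi and E. Giusti \cite{BDG}. The general shape of our barriers is
taken from that paper: a homogeneous subsolution, an angular
correction and a concave change of the height. The passage from graphs
to cylinders over cones goes back to E. De Giorgi \cite{DG}.

The closest earlier work is that of L. Simon \cite{SimonEntire}, who
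constructed entire graphs for a large class of isoparametric cones.
For such a cone in $\R^n$ with $g$ distinct principal curvatures, the
growth exponent is the smaller root of
$\kappa^2-(n-1)\kappa+g(n-2)=0$. By the restrictions on $g$ and $n$
due to H.\,F. M\"unzner \cite{Munzner} and U. Abresch \cite{Abresch},
this root is at most $7$ whenever it is real. The growth problem is
also discussed in \cite{Yau,Mooney}. Recently, M. del Pino and J. Wei
\cite{dPW} obtained entire graphs for the fractional perimeter that
are modelled on the Simons cone.

Area-minimizing isoparametric cones were found by H.\,B. Lawson
\cite{Lawson}, D. Ferus and H. Karcher \cite{FK} and G. Lawlor
\cite{Lawlor}, among others. L. Simon \cite{SimonSing} realized
arbitrary closed sets as singular sets of stable minimal
hypersurfaces, for suitable non-Euclidean metrics.

The quadratic maps that we use come from the Clifford systems of
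D. Ferus, H. Karcher and H.\,F. M\"unzner \cite{FKM}. They are
harmonic morphisms \cite{OuWood}. Producing cones of zero mean
curvature from such maps is a known device, see \cite{BairdG,Tkachev},
and we claim no novelty for it. Composing with these maps occurs in
the work of M. Radeschi \cite{Radeschi} on foliations. The algebra in
Section \ref{dirichlet sec} is a Laplacian algebra in the sense of
R. Mendes and M. Radeschi \cite{MR}.

\subsection*{Organization of the paper}
We define the cones and the exponents in Section \ref{def sec} and
derive differential identities in Section \ref{id sec}. Section
\ref{barrier sec} contains the two barriers. In Section
\ref{dirichlet sec} we show that the approximate solutions vanish on
the cone, so that the barriers apply. Theorem \ref{graph thm intro} is
proved in Section \ref{existence sec} and Theorem \ref{cone thm intro}
in Section \ref{shadow sec}. The classical results that we use are
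stated in an appendix.

\subsection*{Open problems}
\begin{enumerate}
\item How large can the order of growth be in $\R^N$? The dimensions
  in \eqref{dim eq} are presumably far from optimal.
\item What is the lowest dimension in which the answer to (B) is no?
\item Is $u$ determined by its blow-down, up to similarities?
\item Do the cones $C_k$, $k\ge2$, occur as tangent flows at the first
  singular time of a closed mean curvature flow?
\end{enumerate}

\section{Definition of the cones}\label{def sec}

\begin{definition}
  A map $Y\colon\R^n\to\R^l$ is a Clifford map if its components are
  $Y^a(x)=\langle P_ax,x\rangle$ with symmetric trace-free matrices
  $P_a$ that fulfill $P_aP_b+P_bP_a=2\delta_{ab}I$. Equivalently, the
  matrices $P_e:=\sum_ae^aP_a$, $e\in\R^l$, are symmetric, trace-free
  and fulfill $P_e^2=|e|^2I$.
\end{definition}

\begin{lemma}\label{clifford lem}
  Let $Y\colon\R^n\to\R^l$ be a Clifford map.
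  \begin{enumerate}[(i)]
  \item We have $\langle DY^a,DY^b\rangle=4|x|^2\delta_{ab}$ and
    $\Delta Y^a=0$.
  \item We have $|Y(x)|\le|x|^2$, and every unit vector is the image
    of a unit vector. The map $Y$ is surjective and open.
  \item If $|e|=1$, then $Y(P_ex)=2\langle Y(x),e\rangle e-Y(x)$.
  \item If $n>2(l-1)$, then $Y^{-1}(0)$ spans $\R^n$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (i) follows from $DY^a=2P_ax$ and part (iii) from
  $P_eP_aP_e=2e^aP_e-P_a$.

  For $|e|=1$ we have $\langle Y(x),e\rangle=\langle
  P_ex,x\rangle\le|x|^2$, so $|Y(x)|\le|x|^2$. If $x$ is a unit vector
  with $P_ex=x$, this forces $Y(x)=e$. Hence $Y(B_r)=B_{r^2}$. Away
  from the origin, $Y$ is a submersion by (i). This proves (ii).

  The eigenspaces $V_\pm$ of $P_1$ have dimension $n/2>l-1$, and
  $P_2,\ldots,P_l$ interchange them. Given $v\in V_\pm$, choose
  $w\in V_\mp$ with $|w|=|v|$ that is orthogonal to
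  $P_2v,\ldots,P_lv$. Then $Y(v+w)=Y(v-w)=0$, so $v$ lies in the span
  of $Y^{-1}(0)$.
\end{proof}

\begin{definition}\label{cone def}
  With $n_i$ as in \eqref{dim eq}, we fix Clifford maps
  $Y_i\colon\R^{n_i}\to\R^{n_{i-1}}$ as follows.
  \begin{enumerate}[(i)]
  \item $Y_1(y',y''):=|y'|^2-|y''|^2$ on $\R^4\times\R^4$.
  \item $Y_2(v_1,w_1,v_2,w_2):=2(v_1w_1+v_2w_2)$ on $\Oc^4$. Here
    $P_e$ acts on each pair by $(v,w)\mapsto(e\bar w,\bar ve)$, and
    $P_e^2=|e|^2I$ as $\Oc$ is alternative.
  \item For $i\ge3$ and $l=n_{i-1}$, identify $\R^{n_i}$ with
    $(\R^2)^{\otimes l}$ and take
    \[P_a:=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}
    \right)^{\otimes(a-1)}\otimes
    \left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)
    \otimes I^{\otimes(l-a)},\qquad1\le a\le l.\]
  \end{enumerate}
  We set $f_i:=Y_1\circ\dots\circ Y_i$ and
  $C_i:=\{f_i=0\}\subset\R^{n_i}$.
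\end{definition}

The exponents are defined recursively. Let $\kappa_0:=1$, let $p_i$ be
the smaller root of
\begin{equation}\label{root eq}
  p^2-(n_i-1-4\kappa_{i-1})\,p+2\kappa_{i-1}=0,
\end{equation}
and set $\kappa_i:=2\kappa_{i-1}+p_i$. Equation \eqref{root eq} can be
rewritten as
\begin{equation}\label{jacobi eq}
  n_ip_i-\kappa_i=\kappa_i^2-4\kappa_{i-1}^2.
\end{equation}

\begin{lemma}\label{exponent lem}
  All $p_i$ are real and positive. We have $p_1=1$, $\kappa_1=3$ and
  $\frac32\cdot2^i\le\kappa_i<\frac85\cdot2^i$ for $i\ge1$.
\end{lemma}
\begin{proof}
  For $i=1$ and $i=2$, \eqref{root eq} reads $p^2-3p+2=0$ and
  $p^2-19p+6=0$. Hence $\kappa_1=3$ and $1.5<\kappa_2/4<1.59$.

  Let $i\ge3$ and assume the claim for smaller indices. As
  $n_i\ge2^{i+29}$ and $\kappa_{i-1}<2^i$, we have
  $n_i-1-4\kappa_{i-1}\ge n_i/2$, and the roots are real and positive.
  The larger one is at least $n_i/4$, so $p_i\le8\kappa_{i-1}/n_i$.
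  Therefore
  \[\frac32\le\frac{\kappa_i}{2^i}\le\frac{\kappa_2}4
  \prod_{j=3}^i\left(1+\frac4{n_j}\right)<\frac85.\qedhere\]
\end{proof}

From now on we fix $k\ge1$ and write $N=n_k$, $f=f_k$, $C=C_k$ and
$\kappa=\kappa_k$. Define $y_i\colon\R^N\to\R^{n_i}$ by $y_k(x):=x$
and $y_{i-1}:=Y_i\circ y_i$, so that $y_0=f$. We set
\begin{equation}\label{G eq}
  r_i:=|y_i|,\qquad E:=\{f>0\},\qquad Z:=\{y_1=0\},\qquad
  G:=f\cdot\prod_{i=1}^kr_i^{p_i}.
\end{equation}

\begin{remark}\label{basic rem}\leavevmode
  \begin{enumerate}[(i)]
  \item We have $r_{i-1}\le r_i^2$. Hence $r_1,\ldots,r_k$ are
    positive outside $Z$, and in particular in $E$.
  \item The function $G$ is continuous and positively homogeneous of
    degree $\kappa$. By Lemma \ref{clifford lem} (ii),
    $\sup_{B_R}|G|=R^\kappa$.
  \item The maps $y_i$ are open. Hence $\partial E=C$, and
    $C\setminus Z=y_1^{-1}(C_1\setminus\{0\})$ is dense in $C$. It is
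    a smooth hypersurface, as $y_1$ is a submersion outside $Z$.
  \item Replacing $Y_1$ by the Clifford map $-Y_1$ changes the signs
    of $f$ and $G$ and leaves all $r_i$ unchanged. So our results
    about $E$ have counterparts in $\{f<0\}$.
  \end{enumerate}
\end{remark}

\section{Differential identities}\label{id sec}

Throughout, $c$ denotes positive constants that depend only on $k$.
Set $\Lambda_i:=\prod_{j>i}4r_j^2$, with $\Lambda_k=1$. By Lemma
\ref{clifford lem} (i), functions $v,w$ on $\R^{n_i}$ fulfill
\begin{equation}\label{chain eq}
  \Delta(v\circ y_i)=\Lambda_i\,(\Delta v)\circ y_i,\qquad
  \langle D(v\circ y_i),D(w\circ y_i)\rangle
  =\Lambda_i\,\langle Dv,Dw\rangle\circ y_i.
\end{equation}
In this section and the next we work in $E$. There we define
\[s_i:=\log r_i,\qquad\sigma_i:=\Lambda_i/r_i^2,\qquad0\le i\le k.\]

\begin{lemma}\label{s lem}
  For $0\le j\le i\le k$ we have
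  \[\langle Ds_i,Ds_j\rangle=2^{i-j}\sigma_i,\qquad
  \Delta s_i=(n_i-2)\sigma_i,\qquad
  \tfrac12D\log\sigma_i=-Ds_i+\sum_{h>i}Ds_h.\]
  Moreover, $\sigma_{i-1}=4\sigma_i\,r_i^4/r_{i-1}^2\ge4\sigma_i$ for
  $i\ge1$.
\end{lemma}
\begin{proof}
  As a function of $y_i$, $r_j$ is homogeneous of degree $2^{i-j}$.
  The first two identities thus follow from \eqref{chain eq} and
  Euler's relation. The other two follow from the definition of
  $\Lambda_i$.
\end{proof}

We split $\log G=\phi+t$ into a radial and an angular part,
\[\phi:=3s_1+\sum_{i\ge2}p_is_i,\qquad t:=\log\tau,\qquad
\tau:=f/r_1^2\in(0,1],\]
and abbreviate
\[S:=\sigma_1,\qquad W:=|D\phi|^2,\qquad T:=|Dt|^2,\qquad
\beta_j:=\tfrac12\langle D\phi,D\log\sigma_j\rangle.\]
We write $\M[v]=\Delta v+\Lo[v]$ with
\[\Lo[v]:=|Dv|^2\Delta v-\tfrac12\left\langle Dv,D|Dv|^2\right\rangle.\]

\begin{lemma}[The radial part]\label{phi lem}
  There exists $c_0\ge18$, depending only on $k$, such that
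  \begin{enumerate}[(i)]
  \item $9S\le W\le\frac{41}4S$,
  \item $\Delta\phi-\beta_1=W+12S$,
  \item $18S\le\Delta\phi\le c_0S$ and $18SW\le\Lo[\phi]\le c_0SW$,
  \item $e^\phi\ge S^{-\kappa/2}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The recursion for $\kappa_j$ gives
  $3\cdot2^{j-1}+\sum_{i=2}^j2^{j-i}p_i=\kappa_j$. By Lemma
  \ref{s lem}, we get for $j\ge1$
  \begin{equation}\label{phi s eq}
    \langle D\phi,Ds_j\rangle
    =\kappa_j\sigma_j+\sum_{i>j}2^{i-j}p_i\sigma_i.
  \end{equation}
  Summing with the coefficients of $\phi$ yields
  \[W=\sum_{i\ge1}w_i\sigma_i,\qquad w_1:=9,\qquad
  w_i:=p_i(\kappa_i+2\kappa_{i-1})=\kappa_i^2-4\kappa_{i-1}^2>0
  \quad(i\ge2).\]
  As $\sigma_i\le4^{1-i}S$, a telescoping sum gives
  $9S\le W\le4^{1-k}\kappa^2S$. Now (i) follows from Lemma
  \ref{exponent lem}.

  Next, $\Delta\phi=18S+\sum_{i\ge2}(n_i-2)p_i\sigma_i$. We combine
  \eqref{phi s eq}, the formula for $D\log\sigma_j$ and
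  $\sum_{j<h<i}2^{i-h}=2^{i-j}-2$ to obtain
  \[\beta_j=-\kappa_j\sigma_j+\sum_{i>j}(\kappa_i-2p_i)\sigma_i.\]
  According to \eqref{jacobi eq}, this implies
  \begin{equation}\label{beta eq}
    \Delta\phi-\beta_j=18S+\sum_{1<i\le j}(n_i-2)p_i\sigma_i
    +\kappa_j\sigma_j+\sum_{i>j}w_i\sigma_i.
  \end{equation}
  The case $j=1$ is (ii). For a suitable $c_0$, the right-hand side of
  \eqref{beta eq} and $\Delta\phi$ both lie between $18S$ and $c_0S$.
  Since $\Lo[\phi]=\sum_{j\ge1}w_j\sigma_j(\Delta\phi-\beta_j)$, we
  obtain (iii).

  Finally, let $\ell:=S^{-1/2}$. For $i\ge1$ we have
  $r_i=(\Lambda_i/\sigma_i)^{1/2}\ge\ell\prod_{j>i}r_j$. Downward
  induction gives $r_i\ge\ell^{2^{k-i}}$, and (iv) follows.
\end{proof}

\begin{theorem}\label{identity thm}
  Let $\chi\in C^2(\R)$, $L:=\phi+\chi(t)$, $m:=\chi'(t)$ and
  $m':=\chi''(t)$. Then $T=4S\left(\tau^{-2}-1\right)$ and
  \begin{align*}
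    |DL|^2&=W+m^2T,\\
    \Delta L+|DL|^2&=\Delta\phi+W-16mS+\left(m^2-m+m'\right)T,\\
    \Lo[L]&=\Lo[\phi]-16mSW
    +\left[\left(m^2-m+m'\right)W-12m^2(m-1)S\right]T.
  \end{align*}
\end{theorem}
\begin{proof}
  We have $t=s_0-2s_1$. Lemma \ref{s lem} shows that
  $\langle Dt,Ds_i\rangle=0$ for $i\ge1$. Hence $Dt$ is orthogonal to
  $D\phi$, $DS$ and $DW$. The same lemma gives
  \[T=\sigma_0-4S=4S\left(e^{-2t}-1\right),\qquad
  \Delta t=-\sigma_0-12S=-T-16S.\]
  Therefore $|DL|^2=W+m^2T$ and $\Delta L=\Delta\phi-m(T+16S)+m'T$,
  which proves the first two identities. The formula for $T$ also
  yields
  \[\tfrac12\langle Dt,DT\rangle=-T(T+4S),\qquad
  \tfrac12\langle D\phi,DT\rangle=\beta_1T.\]
  We obtain
  \begin{align*}
    \tfrac12\left\langle DL,D|DL|^2\right\rangle
    =&\,\tfrac12\langle D\phi,DW\rangle+m^2\beta_1T+m^2m'T^2
    -m^3T(T+4S),\\
    |DL|^2\Delta L=&\,W\Delta\phi-16mSW+(m'-m)WT\\
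    &\,+m^2T\Delta\phi+m^2m'T^2-m^3T(T+16S).
  \end{align*}
  Subtract and use Lemma \ref{phi lem} (ii).
\end{proof}

\begin{remark}
  Let $g:=e^L$ and let $\Psi$ be a $C^2$-function with $\Psi'>0$. Set
  \[b:=g\Psi'(g),\qquad\omega:=-g\Psi''(g)/\Psi'(g).\]
  The chain rule gives $\Lo[\Psi(g)]=b^3\Lo[L]$, and hence
  \begin{equation}\label{height eq}
    \M[\Psi(g)]=b\left(b^2\Lo[L]+\Delta L+(1-\omega)|DL|^2\right).
  \end{equation}
\end{remark}

\section{Barriers}\label{barrier sec}

\begin{theorem}[Lower barrier]\label{lower thm}
  We have $\M[G]>0$ in $E$.
\end{theorem}
\begin{proof}
  Take $\chi(t)=t$ and $\Psi(g)=g$, so that $m=1$ and $m'=\omega=0$.
  By Theorem \ref{identity thm} and Lemma \ref{phi lem},
  \[\Lo[L]=\Lo[\phi]-16SW\ge2SW,\qquad
  \Delta L+|DL|^2=\Delta\phi+W-16S\ge11S.\]
  The claim follows from \eqref{height eq}.
\end{proof}

We construct the upper barrier in two steps. First we change the
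angular part so that $\Lo$ becomes negative. Let
$\delta:=\frac1{10\kappa}\le\frac1{30}$ and
\begin{equation}\label{L eq}
  \chi(t):=t+\frac{c_0}\delta\log\left(1+24e^{\delta t}\right),\qquad
  L:=\phi+\chi(t),\qquad g:=e^L.
\end{equation}
Then $G\le g\le cG$. We have $m=1+q$, where
\[q:=c_0\,\frac{24\tau^\delta}{1+24\tau^\delta}\in(0,c_0),
\qquad0\le m'\le\delta q.\]

\begin{lemma}\label{level lem}
  There exists $c_1$, depending only on $k$, such that the function
  $L$ in \eqref{L eq} fulfills
  \[\Lo[L]\le-\tfrac12S(S+qT)\qquad\text{and}\qquad
  \Delta L+|DL|^2\le c_1(S+qT).\]
\end{lemma}
\begin{proof}
  We have $m^2-m+m'\le mq+\delta q\le(1+\delta)m^2q$. As $m\le1+c_0$,
  the second claim follows from Theorem \ref{identity thm} and Lemma
  \ref{phi lem}. Since $(1+\delta)W\le11S$, the square bracket in
  Theorem \ref{identity thm} is at most $-m^2qS\le-qS$. Hence
  \[\Lo[L]\le(c_0-16m)SW-qST.\]
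  If $24\tau^\delta\ge1$, then $m\ge1+c_0/2$ and
  $\Lo[L]\le-S^2-qST$.

  Otherwise $\tau\le\frac12$, so $T\ge3S\tau^{-2}$, and
  $q\ge12c_0\tau^\delta$. This gives $qT\ge36c_0S$ and
  \[\Lo[L]\le11c_0S^2-qST\le-S^2-\tfrac12qST.\qedhere\]
\end{proof}

It remains to absorb the term $\Delta L+|DL|^2$ in \eqref{height eq}.
Powers of the height achieve this near all parts of $C$ at once.

\begin{theorem}[Upper barrier]\label{upper thm}
  Let $g$ be as in \eqref{L eq}. If $B\ge1$ is sufficiently large,
  depending only on $k$, then
  \[\ol u:=g+B\left(g^{1-\delta}+g^\delta\right)\]
  fulfills $\M[\ol u]<0$ in $E$. Moreover, $\ol u$ extends
  continuously by zero to $\partial E$, and $G\le\ol u\le c(1+G)$.
\end{theorem}
\begin{proof}
  Once $B$ is fixed, the last sentence follows from $G\le g\le cG$. In
  the rest of the proof, the constants $c$ do not depend on $B$.

  Write $\ol u=\Psi(g)=g+V$ with $V:=B\left(g^{1-\delta}
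  +g^\delta\right)$. Then $\delta(g+V)\le b\le g+V$ and
  $\omega=\delta(1-\delta)V/b$. Therefore
  \begin{equation}\label{omega eq}
    \tfrac\delta4\min\left\{1,Bg^{-\delta}\right\}\le\omega\le1.
  \end{equation}
  Equation \eqref{height eq}, Lemma \ref{level lem} and $|DL|^2\ge T$
  imply
  \begin{equation}\label{M est eq}
    \frac{\M[\ol u]}b\le\left(c_1-\tfrac12b^2S\right)(S+qT)-\omega T.
  \end{equation}
  This is negative wherever $b^2S>2c_1$.

  Consider a point where $b^2S\le2c_1$. There $S^{1/2}\le c/(g+V)$,
  and Lemma \ref{phi lem} (iv) gives
  \[\tau=Ge^{-\phi}\le gS^{\kappa/2}\le c\,g\,(g+V)^{-\kappa}.\]
  If $g\le1$, then $(g+V)^\kappa\ge B^\kappa g^{\delta\kappa}\ge Bg$.
  If $g\ge1$, then $(g+V)^\kappa\ge(g+V)^2\ge g\max\{g,B\}$. In both
  cases $\tau\le c/\max\{g,B\}$. In view of \eqref{omega eq}, we
  deduce
  \[\tau^\delta\le cB^{-\delta}\min\left\{1,B^\delta g^{-\delta}\right\}
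  \le cB^{-\delta}\omega.\]
  For large $B$ we have $\tau\le\frac12$, and so
  $0<S\le\tau^2T\le\tau^\delta T$. As $q\le24c_0\tau^\delta$, we get
  \[c_1(S+qT)\le c\tau^\delta T\le cB^{-\delta}\omega T<\omega T\]
  if $B$ is large enough. Hence \eqref{M est eq} is negative at this
  point, too.
\end{proof}

\section{The Dirichlet problem}\label{dirichlet sec}

Our barriers are defined in $E$ only, so we need solutions that vanish
on $C$. For $k=1$ this follows from the symmetries of the Simons cone.
In general we have no group at our disposal and use an algebra of
polynomials instead. Set
\[\A:=\R\left[r_1^2,\ldots,r_k^2,f^2\right],\qquad\B:=f\cdot\A.\]

\begin{lemma}\label{algebra lem}
  Let $a\in\A$ and $v\in\B$. Then $|Dv|^2\in\A$ and
  $\divergenz(a\,Dv)\in\B$. For $R>0$, the Laplacian maps
  $\B_R:=\left(R^2-|x|^2\right)\B\subset\B$ onto $\B$.
\end{lemma}
\begin{proof}
  All $\Lambda_i$ belong to $\A$. For $1\le j\le i\le k$,
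  \eqref{chain eq} gives
  \begin{gather*}
    \Delta r_i^2=2n_i\Lambda_i,\qquad\Delta f=0,\qquad
    |Df|^2=\Lambda_0,\\
    \left\langle Dr_i^2,Dr_j^2\right\rangle=2^{i-j+2}\Lambda_ir_j^2,
    \qquad\left\langle Dr_i^2,Df\right\rangle=2^{i+1}\Lambda_if.
  \end{gather*}
  These formulas respect the parity in $f$, so the first two claims
  follow from the product rule.

  As $|x|^2=r_k^2$, the linear map
  $v\mapsto\Delta\left(\left(R^2-|x|^2\right)v\right)$ sends the
  elements of $\B$ of degree at most $d$ to elements of the same kind.
  It is injective by the maximum principle. Hence it is surjective for
  every $d$.
\end{proof}

\begin{proposition}\label{vanish prop}
  Let $u_R\in C^\infty(B_R)\cap C^0\left(\ol{B_R}\right)$ solve
  \eqref{mse} in $B_R$ with $u_R=G$ on $\partial B_R$. Then $u_R=0$ on
  $C\cap\ol{B_R}$.
\end{proposition}
\begin{proof}
  By the Weierstrass approximation theorem, $G$ is a uniform limit on
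  $\ol{B_R}$ of elements of $\B$. By Theorem \ref{comparison thm}, the
  corresponding solutions converge uniformly. So it suffices to
  consider the solution $u\in C^\infty\left(\ol{B_R}\right)$ with
  boundary values $\psi\in\B$, see Theorem \ref{dirichlet thm}.

  Choose a smooth, rotationally symmetric function $F$ on $\R^N$ such
  that $D^2F$ lies between two positive multiples of the identity and
  $F(\xi)=\sqrt{1+|\xi|^2}$ for $|\xi|\le1+\sup|Du|$. Then
  $DF(\xi)=\alpha\left(|\xi|^2\right)\xi$ with a continuous function
  $\alpha$. The strictly convex functional $\int_{B_R}F(Dv)$ has
  exactly one critical point in $\psi+H^1_0(B_R)$, namely $u$.

  Let $V_0$ be the closure of $\B_R$ in $H^1_0(B_R)$, and let $v$
  minimize the functional in $\psi+V_0$. The vector field $X:=DF(Dv)$
  fulfills
  \begin{equation}\label{EL eq}
    \int_{B_R}\langle X,D\eta\rangle=0\quad\text{for all }\eta\in V_0.
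  \end{equation}
  Choose $v_j\in\B$ with $v_j\to v$ in $H^1(B_R)$. Since $DF$ is
  Lipschitz continuous, $\alpha\left(|Dv_j|^2\right)Dv_j\to X$ in
  $L^2$. We approximate $\alpha$ by polynomials and use
  $|Dv_j|^2\in\A$ to find $a_j\in\A$ with $a_jDv_j\to X$ in $L^2$.
  According to Lemma \ref{algebra lem}, there exist $\eta_j\in\B_R$
  with $\Delta\eta_j=\divergenz(a_jDv_j)$. They converge in
  $H^1_0(B_R)$ to the weak solution $\eta$ of
  $\Delta\eta=\divergenz X$. Thus $\eta\in V_0$, and \eqref{EL eq}
  yields
  \[\int_{B_R}|D\eta|^2=\int_{B_R}\langle X,D\eta\rangle=0.\]
  Hence $\divergenz X=0$, and therefore $v=u$.

  We have shown that $u$ is a limit in $H^1(B_R)$ of polynomials that
  vanish on $C$. So its trace on the smooth hypersurface
  $(C\setminus Z)\cap B_R$ is zero. The claim follows from continuity
  and Remark \ref{basic rem} (iii).
\end{proof}

\section{Existence}\label{existence sec}

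\begin{theorem}[Existence]\label{exist thm}
  There exists a smooth solution $u\colon\R^N\to\R$ of \eqref{mse}
  with $\sign u=\sign f$ and
  \begin{equation}\label{bounds eq}
    |G|\le|u|\le c\,(1+|G|)\quad\text{in }\R^N.
  \end{equation}
\end{theorem}
\begin{proof}
  For $R>0$, Theorem \ref{dirichlet thm} provides a solution $u_R$ as
  in Proposition \ref{vanish prop}. The boundary of $E\cap B_R$ is
  contained in $C\cup\partial B_R$, and on it we have
  $G=u_R\le\ol u$. Theorems \ref{lower thm}, \ref{upper thm} and
  \ref{comparison thm} imply
  \[G\le u_R\le\ol u\le c(1+G)\quad\text{in }E\cap B_R.\]
  By Remark \ref{basic rem} (iv), we also have
  $|G|\le-u_R\le c(1+|G|)$ in $\{f<0\}\cap B_R$. These bounds do not
  depend on $R$. According to Theorem \ref{compact thm}, a sequence
  $u_{R_j}$ with $R_j\to\infty$ converges locally smoothly to an
  entire solution. The limit inherits the bounds and vanishes on $C$.
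\end{proof}

\begin{proof}[Proof of Theorem \ref{graph thm intro}]
  Combine Theorem \ref{exist thm}, Lemma \ref{exponent lem} and Remark
  \ref{basic rem} (ii).
\end{proof}

\section{The shadows of the graphs}\label{shadow sec}

We now pass from the smooth graph to the singular cone.

\begin{proposition}\label{shadow prop}
  The set $E$ minimizes perimeter in $\R^N$. As $\lambda\to\infty$,
  the subgraphs of $u_\lambda(x):=u(\lambda x)/\lambda$ converge to
  $E\times\R$ in $L^1_{\mathrm{loc}}\left(\R^{N+1}\right)$.
\end{proposition}
\begin{proof}
  By \eqref{bounds eq}, $|u_\lambda|\ge\lambda^{\kappa-1}|G|$, and
  $\sign u_\lambda=\sign f$. Hence $u_\lambda\to+\infty$ in $E$ and
  $u_\lambda\to-\infty$ in $\{f<0\}$. As $C$ has Lebesgue measure
  zero, the subgraphs converge. Each $u_\lambda$ solves \eqref{mse}.
  By Theorem \ref{minimizer thm}, the subgraphs, their limit
  $E\times\R$ and finally $E$ minimize perimeter.
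\end{proof}

To describe the singularities, we write $Z$ as the disjoint union of
$Z_k:=\{0\}$ and the sets $Z_i:=\{y_i=0,\ y_{i+1}\ne0\}$, $1\le i<k$.

\begin{lemma}\label{strata lem}
  For $1\le i\le k$, the set $Z_i$ is a non-empty smooth submanifold
  of codimension $n_i$. At each of its points, the tangent cone of $C$
  is a rotation of $C_i\times\R^{N-n_i}$.
\end{lemma}
\begin{proof}
  The case $i=k$ is trivial, so let $i<k$. Since
  $n_{i+1}>2(n_i-1)$, Lemma \ref{clifford lem} (iv) shows that
  $Y_{i+1}$ has a non-trivial zero. As $y_{i+1}$ is surjective,
  $Z_i\ne\emptyset$.

  Let $z\in Z_i$. Then $\Lambda_i(z)>0$. By \eqref{chain eq}, the rows
  of $\Lambda_i(z)^{-1/2}Dy_i(z)$ are orthonormal. Let $\pi$ be the
  orthogonal projection onto the kernel of $Dy_i(z)$. The map
  \[x\mapsto\left(\Lambda_i(z)^{-1/2}y_i(x),\,\pi(x-z)\right)\]
  is a local diffeomorphism near $z$ whose differential at $z$ is an
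  isometry. It maps $Z_i$ to $\{0\}\times\R^{N-n_i}$ and
  $C=y_i^{-1}(C_i)$ to $C_i\times\R^{N-n_i}$.
\end{proof}

For a hypercone $K\subset\R^n$, let
$\Theta(K):=\Hm^{n-1}(K\cap B_1)/\Hm^{n-1}\left(B_1^{n-1}\right)$ be
its density at the origin. For even $n$, let $\theta_n$ be the density
of the Simons cone
$\left\{(x',x'')\in\R^{n/2}\times\R^{n/2}\colon|x'|=|x''|\right\}$.

\begin{lemma}\label{density lem}
  We have $\Theta(C_i)=\theta_{n_1}\cdots\theta_{n_i}$, and
  $\theta_n^2\ge12/7$ for $n\ge8$.
\end{lemma}
\begin{proof}
  For $i=1$, the formula holds by definition. Let $i\ge2$ and write
  $Y=Y_i$, $n=n_i$ and $l=n_{i-1}$. Let $K\subset\R^l$ be $C_{i-1}$ or
  a hyperplane through the origin. By Lemma \ref{strata lem}, we may
  disregard the origin, the singular set of $K$ and their preimages,
  since these sets have codimension at least $8$. By Lemma
  \ref{clifford lem} (i), the Jacobian of $Y\colon Y^{-1}(K)\to K$ is
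  $(2|x|)^{l-1}$. The coarea formula gives
  \[\Hm^{n-1}\left(Y^{-1}(K)\cap B_1\right)=\int_K\gamma\,d\Hm^{l-1},
  \qquad\gamma(y):=\int_{Y^{-1}(y)\cap B_1}(2|x|)^{1-l}\,d\Hm^{n-l}.\]
  The maps $P_e$ with $|e|=1$ are isometries. By Lemma
  \ref{clifford lem} (iii), $\gamma$ is invariant under all maps
  $y\mapsto2\langle y,e\rangle e-y$. Hence $\gamma$ depends only on
  $|y|$, and $\Theta\left(Y^{-1}(K)\right)/\Theta(K)$ is the same for
  both choices of $K$. The preimage of a hyperplane is a cone
  $\{\langle P_ex,x\rangle=0\}$, which is a Simons cone. Therefore
  $\Theta(C_i)=\theta_{n_i}\Theta(C_{i-1})$.

  Let $n=2d$. The link of the Simons cone is the product of two
  $(d-1)$-spheres of radius $2^{-1/2}$. The duplication formula yields
  \[\theta_n=\frac{2^{1-d}\left|\mathbb S^{d-1}\right|^2}
  {\left|\mathbb S^{2d-2}\right|}
  =2\,\frac{\Gamma\left(\frac{d+1}2\right)}{\Gamma\left(\frac d2\right)}
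  \cdot\frac{\Gamma\left(d-\frac12\right)}{\Gamma(d)}.\]
  As $\log\Gamma$ is convex, we have
  $s-\frac12\le\Gamma\left(s+\frac12\right)^2/\Gamma(s)^2\le s$ for
  $s>\frac12$. Thus $\theta_n^2\ge2(n-2)/(n-1)\ge12/7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone thm intro}]
  Part (i) is Proposition \ref{shadow prop}, and (ii) follows from
  Lemma \ref{density lem}.

  By Lemmata \ref{strata lem} and \ref{density lem}, the density of
  $C$ equals $1$ on $C\setminus Z$ and $\Theta(C_i)$ on $Z_i$, and
  $1<\Theta(C_1)<\dots<\Theta(C_k)$. So the singular set is exactly
  $Z$, and we obtain (iv). The origin is the only point of density
  $\Theta(C_k)$, which proves (iii).

  Let $k\ge2$. By Lemma \ref{strata lem}, $Z$ has dimension $N-8$. If
  the cone $Z$ were a $C^1$-submanifold near the origin, it would
  coincide with its tangent space there. However, $Z$ contains
  $Y_k^{-1}(0)$, which spans $\R^N$ by Lemma \ref{clifford lem} (iv).
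  This proves (v).
\end{proof}

\begin{corollary}
  The area ratios at infinity of entire minimal graphs admit no bound
  that is independent of the dimension. For the solution of Theorem
  \ref{exist thm},
  \[\lim_{R\to\infty}
  \frac{\Hm^N\left(\graph u\cap B_R^{N+1}\right)}
  {\Hm^N\left(B_R^N\right)}=\Theta(C_k)\ge(12/7)^{k/2}.\]
\end{corollary}
\begin{proof}
  By Theorem \ref{minimizer thm} (ii), the perimeter measures in
  Proposition \ref{shadow prop} converge. The limit gives no mass to
  the unit sphere, and $\Theta(C_k\times\R)=\Theta(C_k)$.
\end{proof}

\appendix
\section{Known results on minimal graphs and minimizing sets}

We collect the classical facts used above. A set of locally finite
perimeter in $\R^n$ is said to minimize perimeter if no compactly
supported modification decreases its perimeter in a ball that contains
the modification. Its boundary is then called an area-minimizing
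boundary.

\begin{theorem}[Dirichlet problem {\cite[Chapter 16]{GT}}]
  \label{dirichlet thm}
  For every $\psi\in C^0(\partial B_R)$ there is a unique solution
  $u\in C^\infty(B_R)\cap C^0\left(\ol{B_R}\right)$ of \eqref{mse}
  with $u=\psi$ on $\partial B_R$. If $\psi$ is smooth, then
  $u\in C^\infty\left(\ol{B_R}\right)$.
\end{theorem}

\begin{theorem}[Comparison principle {\cite[Theorem 10.1]{GT}}]
  \label{comparison thm}
  Let $U\subset\R^N$ be bounded and open, and let
  $v,w\in C^2(U)\cap C^0\left(\ol U\right)$. If $\M[v]\ge0\ge\M[w]$ in
  $U$ and $v\le w$ on $\partial U$, then $v\le w$ in $U$.
\end{theorem}

The next statement follows from the interior gradient estimate of
E. Bombieri, E. De Giorgi and M. Miranda \cite{BDM} and elliptic
regularity theory.

\begin{theorem}[Compactness {\cite[Chapter 16]{GT}}]
  \label{compact thm}
  A locally uniformly bounded sequence of solutions of \eqref{mse} in
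  an open set has a subsequence that converges locally smoothly to a
  solution.
\end{theorem}

\begin{theorem}[Minimizing sets {\cite[Chapters 9 and 14]{Giusti}}]
  \label{minimizer thm}\leavevmode
  \begin{enumerate}[(i)]
  \item The subgraph of an entire solution of \eqref{mse} minimizes
    perimeter.
  \item If sets that minimize perimeter converge in
    $L^1_{\mathrm{loc}}$, then the limit minimizes perimeter and the
    perimeter measures converge weakly.
  \item A set $U\subset\R^n$ minimizes perimeter if and only if
    $U\times\R\subset\R^{n+1}$ does.
  \end{enumerate}
\end{theorem}

\end{document}
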